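\documentclass[11pt,letterpaper]{article}

\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\tn}[1]{\left|#1\right|_{\mathbb T}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\est}{est}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Approximating Edit Distance in One Pass and Subpolynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a randomized algorithm that reads two strings of length at most $n$
once and approximates their edit distance within a factor of
$2^{O(\sqrt{\log n\log\log n})}$, using $2^{O(\sqrt{\log n\log\log n})}$ bits
of memory and $n^{1+o(1)}$ time. To our knowledge, every earlier streaming
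algorithm needed polynomial space or lost a polynomial factor. The algorithm
rests on sketches that can be \emph{concatenated}: sketches of $x$ and $x'$
suffice to compute a sketch of $xx'$. We obtain the same approximation and
space for streaming pattern matching, with no bound on the number of errors.
\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ed(x,y)$ is the length of a shortest sequence of
single-symbol insertions, deletions, and substitutions that turns $x$ into $y$.
Andoni and Onak~\cite{AO} gave the first algorithm that approximates it within
$n^{o(1)}$ in $n^{1+o(1)}$ time. Their motivation was data too large for
quadratic time. Their algorithm, however, holds both strings in memory,
together with a vector for every position, and it must process the two strings
jointly.

For \emph{equality} of strings none of this is needed. A Karp--Rabin
fingerprint~\cite{KR} is short, is computed from one string in one pass, and
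can be combined with the fingerprint of another string to give that of their
concatenation. We ask whether edit distance can be approximated from a
fingerprint with these properties.

\paragraph{Prior results on streaming and sketching.}
If the distance is at most $k$, it can be computed in one pass and
$(k\log n)^{O(1)}$ space~\cite{BZ}, and pattern matching with $k$ edits takes
$k^2\log^{O(1)}n$ space~\cite{KPS,BK}. These bounds are polynomial in $n$ when
$k$ is. The embedding of Chakraborty, Goldenberg, and Kouck\'y~\cite{CGK} can be
evaluated in polylogarithmic space, but it may square the distance, which gives
an $O(\sqrt n)$ approximation. Much better approximations are known if the
algorithm has random access to one of the strings~\cite{FHRS,CJLZ}.

The $\ell_1$ embedding of Ostrovsky and Rabani~\cite{OR} yields short sketches
with approximation $2^{O(\sqrt{\log n\log\log n})}$, and it underlies the exact
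sketches of Kouck\'y and Saks~\cite{KS}. It is computed with the whole string at
hand, and Andoni and Onak pointed out that even subquadratic time was not known
to suffice. The usual way to make a sketch work in a stream is to make it
linear. This is impossible here, since a linear sketch with approximation $D$
needs size $\Omega(n/D)$~\cite{AGMP}.

\paragraph{Our result.}
We keep the approximation and the running time of~\cite{AO} while reading the
input once and storing almost none of it. Throughout, the alphabet has size
$n^{O(1)}$, the bound $n$ is known in advance, and
\[
M=2^{\lceil\sqrt{\log n\log\log n}\,\rceil}.
\]

\begin{theorem}\label{thm:main}
Suppose that strings $x$ and $y$ of length at most $n$ arrive symbol by symbol,
in an arbitrary interleaving. A one-pass algorithm approximates $\ed(x,y)$
within a factor of $M^{O(1)}$, with high probability, using $M^{O(1)}$ bits of
memory and $n\cdot M^{O(1)}$ total time.
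\end{theorem}

The memory bound includes all random bits. The theorem follows from a more
general statement.

\begin{theorem}\label{thm:sketch}
Given a shared random seed of $M^{O(1)}$ bits, strings of length at most $n$
have sketches of $M^{O(1)}$ bits that support the following operations, each in
space $M^{O(1)}$.
\begin{enumerate}
\item A sketch of a single symbol can be computed in time $M^{O(1)}$.
\item From sketches of $x$ and $x'$, a sketch of $xx'$ can be computed in time
$|xx'|\cdot M^{O(1)}$.
\item From sketches of $x$ and $y$, a number can be computed in time
$n\cdot M^{O(1)}$ that, with high probability, lies between $\ed(x,y)$ and
$M^{O(1)}\ed(x,y)$.
\end{enumerate}
\end{theorem}

The proof gives an \emph{oblivious} randomized embedding with the
Ostrovsky--Rabani distortion that is computable in near-linear time. Its target
is squared Euclidean distance rather than $\ell_1$. We also give two
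applications. One is to strings whose pieces are held by different machines. The
other is to pattern matching: for a streamed pattern of length $n$ and a streamed
text, we approximate the distance from the pattern to every length-$n$ substring
of the text within $M^{O(1)}$, in space $M^{O(1)}$.

\subsection{Preliminaries and Notation}

Logarithms are binary and $n$ is sufficiently large. We write $A\lesssim B$ if
$A\le B\log^C n$ for an absolute constant $C$. \emph{With high probability} means
with probability $1-n^{-c}$, for any desired constant $c$. Let $h$ be the least
integer with $M^h\ge n$, and put
\[
m=\lceil\log^2n\rceil,\qquad L_j=M^j,\qquad R_0=0,\qquad R_j=2mL_j\quad(j\ge1).
\]
Then $(\log n)^{O(h)}=M^{O(1)}$, and both $n^{O(h)}2^{-m}$ and $n^{O(h)}e^{-M}$
are $n^{-\omega(1)}$.

\paragraph{Strings.}
We add a blank symbol $\#$ to the alphabet. Finite strings are indexed from $0$,
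and $X,Y$ denote strings indexed by $\Z$. For an integer interval $I$, let $X[I]$
be the substring on $I$, and let $\ed_I(X,Y)=\ed(X[I],Y[I])$.

\begin{fact}\label{fct:ed}\leavevmode
\begin{enumerate}
\item If $I\subseteq I_1\cup\dots\cup I_k$, then $\ed_I(X,Y)\le\sum_i\ed_{I_i}(X,Y)$.
\item $\ed(X[I],X[I+s])\le2|s|$.
\item Let $d=\ed_I(X,Y)$, and let intervals $I_1,\dots,I_k\subseteq I$ cover no
point more than $\rho$ times. There are shifts $|s_i|\le d$ with
$\sum_i\ed(X[I_i],Y[I_i+s_i])\le2\rho d$.
\end{enumerate}
\end{fact}

\begin{proof}
Edit distance is subadditive under concatenation, and it does not increase when
the first (or last) symbol is removed from both strings. This gives (i), and (ii)
is clear. For (iii), an optimal alignment matches $X[I_i]$ to a substring of $Y$
at some cost $d_i$, where $\sum_id_i\le\rho d$. That substring starts within $d$
of the start of $I_i$, and correcting its length costs at most another $d_i$.
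\end{proof}

\paragraph{Random signs.}
A \emph{sign vector} has $4$-wise independent uniform $\pm1$ entries. Its seed has
length logarithmic in its dimension. For a real vector $z$ and a sign vector
$\epsilon$, the fourth moment bound of~\cite{AMS} and the Paley--Zygmund inequality
give
\begin{equation}\label{eqn:signs}
\E\langle\epsilon,z\rangle^2=\|z\|^2,\qquad
\Pr\big[\langle\epsilon,z\rangle^2\ge\|z\|^2/2\big]\ge1/12.
\end{equation}
Norms are Euclidean. In such inner products a complex vector is read as a real
vector of twice the dimension.

\paragraph{Fourier transform.}
Let $\ee(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$, and let $\tn\theta$ be the distance
from $\theta$ to $\Z$. For $f$ on $\Z_Q$, put
$\hat f(\omega)=\frac1Q\sum_qf(q)\ee(-\omega q/Q)$, so that
$\sum_\omega|\hat f(\omega)|^2=\frac1Q\sum_q|f(q)|^2$. A function on $\Z$ supported
on at most $Q$ consecutive integers is also viewed as a function on $\Z_Q$. We use
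the standard bounds
\begin{equation}\label{eqn:dirichlet}
\Big|\sum_{k=0}^{N-1}\ee(k\theta)\Big|\le\frac1{2\tn\theta},\qquad\text{and}\qquad
\Big|\sum_{k=0}^{N-1}\ee(k\theta)\Big|\ge\frac{2N}\pi\quad\text{if }\tn\theta\le\frac1{2N}.
\end{equation}

\subsection{Techniques}

As in~\cite{OR,AO}, we attach vectors to all substrings of lengths
$L_0,L_1,\dots,L_h$, and compute each level from the previous one. We design the
vectors so that the \emph{table} of $L_j$ consecutive level-$j$ vectors has a
description of $M^{O(1)}$ bits, which we call a \emph{chart}. A chart reproduces its
table with error $n^{-\omega(1)}$. It therefore makes no difference where one chart
ends and the next begins. This matters because insertions and deletions put these
boundaries in different places in the two strings.

To make the table compressible, we turn the previous level into a scalar signal
indexed by position. At each position we take the Fourier transform of this signal
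in a smooth window, multiply the coefficients by random weights, and keep only the
large ones. With constant probability, the weights turn any substantial difference
between two signals into a difference in one large coefficient. Keeping the large
coefficients can be done by a map with a constant Lipschitz constant, so a level
loses only a polylogarithmic factor. As the window slides, each coefficient equals
a known phase times a polynomial of low degree, up to a tiny error. A chart stores
the polynomials of the few coefficients that are ever kept.

Several ingredients are borrowed. The recursion, and the use of the multiset of
shifts of a substring, are due to Ostrovsky and Rabani. Estimating a norm from the
coordinates that are large after random sampling or scaling goes back
to~\cite{IW,AKO}. Random affine permutations of the spectrum, box filters, and the
binary search for large coefficients come from sparse Fourier
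transforms~\cite{GGIMS,AGS}. Fourier coefficients were used to sketch strings under
cyclic shifts in~\cite{AGMP}.

\subsection{Recent Work}

With random access to the input, edit distance has a constant-factor approximation
in $n^{1+\varepsilon}$ time~\cite{AN}, and a recent preprint gives a
$(1+\varepsilon)$-approximation in $n^{1+o(1)}$ time~\cite{OAI1}. We do not improve on
these algorithms in their model. Another preprint shows that every embedding of edit
distance into $\ell_1$ has distortion $M^{\Omega(1)}$~\cite{OAI2}, so no such
embedding can improve our factor beyond the constant in the exponent. We do not prove
a lower bound for general streaming algorithms.

The closest recent work is Uzna\'nski's Fourier-based streaming algorithm for
approximating text-to-pattern \emph{Hamming} distances in small space~\cite{Uz}. For
edit distance, the compressed table has to serve as the input to further nonlinear
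levels, and it must be computed from a signal that we cannot store. Our proofs use
none of these recent results.

\section{Short Overview of the Ostrovsky--Rabani Recursion}

Suppose that substrings of length $\ell$ have been embedded with no contraction and
with expansion $D$. A substring of length $M\ell$ consists of $M$ blocks, and
concatenating their vectors again gives no contraction. One insertion, however,
displaces all later blocks, so the expansion can be as large as $MD$.

Ostrovsky and Rabani avoid this loss by working at each distance threshold $t$
separately. They replace the vector of a block by a summary of the multiset of
vectors of about $t$ of its shifts. A displacement by $s$ changes only an $O(s/t)$
fraction of this multiset, whatever $D$ is. The expansion of the next level is then
$\lesssim D+M$, and after $h$ levels it is $M^{O(1)}$. Andoni and Onak compute vectors
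of this quality for all positions in near-linear time, by embedding each level
non-obliviously.

The obstacle in a stream is that a new vector depends on old vectors at positions
$M\ell$ apart. We must remember a table of that length. At threshold $1$ its entries
act like fingerprints of all the length-$\ell$ substrings, and the table of
Karp--Rabin fingerprints takes about as much space as the string itself. We
therefore follow the concatenation and the averaging over shifts by a third step that
makes the table compressible.

\section{Proof of the Main Theorem}

A \emph{level-$j$ field} assigns a complex vector $v^X_{j,t}(p)$ to every string $X$,
position $p\in\Z$, and threshold $t\in\{1,2,4,\dots,L_j\}$. For given $j$, $t$, and
seed, this vector is a function of the substring $X[p-R_j,p+R_j]$ alone. In
particular, statements about position $0$ apply to any positions, by translating the
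strings. We need two building blocks.

\begin{theorem}\label{thm:field}
A seed of $M^{O(1)}$ bits defines fields of levels $j=0,\dots,h$ with the following
properties, where $D_j\le M^{O(1)}$ and $\eta_j\le n^{O(h)}e^{-M}$. For all $X$, $Y$,
$t$, and $s\in\Z$:
\begin{enumerate}
\item $\E\|v^X_{j,t}(0)-v^Y_{j,t}(0)\|^2\le D_j\cdot\ed_{[-R_j,R_j]}(X,Y)/t$.
\item If $\ed_{[0,L_j)}(X,Y)\ge t$, then $\|v^X_{j,t}(0)-v^Y_{j,t}(0)\|^2\ge1$ except with
probability $\eta_j$.
\item $\|v^X_{j,t}(0)-v^X_{j,t}(s)\|^2$ has expectation at most $M^2|s|/t$, and it is at
most $M^2|s|/t+M^{-2}$ except with probability $\eta_j$.
\end{enumerate}
\end{theorem}

A \emph{level-$j$ chart} for an interval $B$ of $L_j$ positions is a string of
$M^{O(1)}$ bits. Given $t$ and the offset of a position $p$ in $B$, it yields in time
$M^{O(1)}$ a sparse vector that approximates $v^X_{j,t}(p)$. The \emph{error} of the
chart is the largest distance between such a vector and the true one. A level-$0$
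chart is a single symbol and has no error.

\begin{theorem}\label{thm:chart}
Fix any seed and $j\ge1$. Suppose we are given $M^{O(1)}$ level-$(j-1)$ charts of error
$\varepsilon\le1$ that cover all positions within $R_j-R_{j-1}$ of $B$. In time
$L_j\cdot M^{O(1)}$ and space $M^{O(1)}$ we can compute a level-$j$ chart for $B$ of error
$n^{O(1)}(\varepsilon+2^{-m})$. None of the exponents depends on $j$.
\end{theorem}

All the charts we build thus have error $n^{O(h)}2^{-m}=n^{-\omega(1)}$. To compare
position $p$ of $X$ with position $q$ of $Y$, we use charts to evaluate
\[
\sum_t2t\,\|v^X_{j,t}(p)-v^Y_{j,t}(q)\|^2 .
\]
We do this for $O(\log n)$ independent seeds, take the minimum, and round it to the
nearest integer. Call the result $\est_j$. From now on all charts are kept for each of
these seeds. With high probability,
\begin{equation}\label{eqn:est}
\ed\big(X[p,p+L_j),Y[q,q+L_j)\big)\le\est_j\le
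M^{O(1)}\ed\big(X[p-R_j,p+R_j],Y[q-R_j,q+R_j]\big).
\end{equation}
The lower bound is Theorem~\ref{thm:field}(ii) for the largest threshold not exceeding
the distance. The upper bound follows from Theorem~\ref{thm:field}(i) and Markov's
inequality.

We first derive the results of the introduction, and then prove
Theorems~\ref{thm:field} and~\ref{thm:chart}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sketch}]
The level-$j$ field of a finite string $x$ is determined on its \emph{interior}
$I_j(x)=[R_j,|x|-R_j)$. A sketch of $x$ consists of $|x|$ and, for each $j\le h$ with
$|I_j(x)|\ge L_j$, a list of level-$j$ charts with their locations. These charts lie in
$I_j(x)$ and form a minimal cover of the positions of $I_j(x)$ within $3R_{j+1}$ of $0$
or $|x|$. In a minimal cover by intervals no point is covered three times. So there
are $O(R_{j+1}/L_j)=O(mM)$ charts per level, and the sketch has $M^{O(1)}$ bits. A single
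symbol needs only its level-$0$ chart.

To concatenate $x$ and $x'$, we go through the levels with $|I_j(xx')|\ge L_j$ in
increasing order. At level $j$ we cover every $p\in I_j(xx')$ that is within $3R_{j+1}$
of $0$, $|x|$, or $|xx'|$. Say that $p$ lies in $x$; the other case is symmetric. If
$p\in I_j(x)$ and $|I_j(x)|\ge L_j$, the sketch of $x$ already covers $p$. This always
happens for $j=0$. Otherwise $p$ is within $R_j+L_j$ of the junction $|x|$. We cover all
such positions by $O(m)$ intervals of length $L_j$ inside $I_j(xx')$, and build their
charts by Theorem~\ref{thm:chart}. The positions that the theorem requires lie in
$I_{j-1}(xx')$, within $2R_j+2L_j\le3R_j$ of the junction, so they were covered at the
previous level. At the end we discard unneeded charts. Only levels with
$L_j\le|xx'|$ take part, so the time is $|xx'|\cdot M^{O(1)}$.

To sketch a stream, keep sketches of consecutive pieces whose lengths are distinct
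powers of two, and concatenate two pieces whenever their lengths become equal. At the
end, concatenate what remains. This stores $O(\log n)$ sketches and takes
$n\cdot M^{O(1)}$ time. The two input strings are handled separately.

To compare $x$ and $y$, let $X$ and $Y$ be these strings padded with blanks on both
sides. Deleting all blanks from two strings does not increase their distance, so
$\ed(x,y)\le\ed_{[0,L_h)}(X,Y)$. Also,
$\ed_{[-R_h,R_h]}(X,Y)\le\ed(x,y)+\big||x|-|y|\big|\le2\ed(x,y)$. The procedures above
apply equally to strings of length $n\cdot M^{O(1)}$. We use them to obtain a sketch of
$\#^{R_h}x\,\#^{R_h+L_h}$, which has a level-$h$ chart covering position $0$ of $X$. We do
the same for $y$, and output $\est_h$. The guarantee is~\eqref{eqn:est}.
\end{proof}

The oblivious embedding mentioned in the introduction is
$x\mapsto\big(\sqrt{2t}\,v^X_{h,t}(0)\big)_t$.

\subsection{Proof of Theorem~\ref{thm:field}}

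Let $v^X_{0,1}(p)$ be the indicator vector of the symbol $X[p]$. The three properties
hold with $D_0=2$ and $\eta_0=0$. Assume that level $j-1$ has been constructed. Write
$\ell=L_{j-1}$, $L=L_j$, $R=R_j$, and fix a threshold $t\le L$. We construct in turn a
vector $V(p)$, a real number $\zeta(p)$, and a sparse vector $w(p)$. We omit the
superscript when only one string is involved.

\subsubsection{Concatenating blocks}

Let
\[
V(p)=\Big(\sqrt{2t'}\;v_{j-1,t'}(p+i\ell)\Big)_{-2M\le i<3M,\ t'\le\min(t,\ell)}.
\]
The $5M$ blocks tile the interval $[p-2L,p+3L)$.

\begin{lemma}\label{lem:concat}
Statement (i) below holds, and (ii) and (iii) hold except with probability
$n^{O(1)}\eta_{j-1}$.
\begin{enumerate}
\item $\E\|V^X(p)-V^Y(p)\|^2\lesssim(D_{j-1}+M^3)\,\ed_{[-R,R]}(X,Y)$ for $|p|\le(m+1)L$.
\item If $\ed_{[0,L)}(X,Y)\ge t$, then $\|V^X(p+\sigma)-V^Y(p+\sigma')\|^2\ge t/2$ for all
$|p|\le L$ and $0\le\sigma,\sigma'\le t/4$.
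\item For both $X$ and $Y$, we have $\|V(p)-V(p+s)\|^2\lesssim t/M$ for all $|p|\le R$ and
$0\le s\le t/M^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $d=\ed_{[-R,R]}(X,Y)$ and $p_i=p+i\ell$. The intervals
$[p_i-R_{j-1},p_i+R_{j-1}]$ lie in $[-R,R]$ and cover each point at most $4m+1$ times.
Take the shifts $s_i$ of Fact~\ref{fct:ed}(iii), and compare $v^X(p_i)$ to $v^Y(p_i)$
through $v^Y(p_i+s_i)$. For each $t'$, property (i) of the previous level bounds the
total contribution of the first differences by $O(mD_{j-1}d)$. Property (iii) bounds that
of the second differences by $O(M\cdot M^2d)$. There are $O(\log n)$ values of $t'$.

(ii) Let $d_i\le\ell$ be the distance between the length-$\ell$ substrings of $X$ at
$p+\sigma+i\ell$ and of $Y$ at $p+\sigma'+i\ell$. The interval $p+\sigma+[-2L,3L)$ contains
$[0,L)$, so Fact~\ref{fct:ed} gives $\sum_id_i\ge t-2|\sigma-\sigma'|\ge t/2$. If $d_i>0$,
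apply property (ii) with the largest threshold $t'\le\min(d_i,t)$. Block $i$ then
contributes at least $2t'\ge\min(d_i,t)$, and these contributions sum to at least $t/2$.

(iii) By property (iii), the squared distance is at most
$\sum_{i,t'}2t'(M^2s/t'+M^{-2})\lesssim M^3s+t/M\le 2t/M$.

Parts (ii) and (iii) use $n^{O(1)}$ events of the previous level.
\end{proof}

Until Section~\ref{sec:final} we fix the seeds of all lower levels, so that $V$ is
deterministic. We call the outcome \emph{good} if (ii) and (iii) of
Lemma~\ref{lem:concat} hold.

\subsubsection{Averaging over shifts}

For $\alpha\in\R$, define $\beta(\alpha)\in\R^{\Z}$ by
$\beta(\alpha)_k=\cos(\pi(\alpha-k)/2)$ if $|\alpha-k|<1$, and $\beta(\alpha)_k=0$ otherwise.
This is a nonnegative unit vector with at most two nonzero entries. The map $\beta$ is
$\frac\pi2$-Lipschitz, and $\beta(\alpha)$ and $\beta(\alpha')$ have disjoint supports when
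$|\alpha-\alpha'|\ge2$. Let $\kappa=100\log M$, choose independent sign vectors
$\epsilon_1,\dots,\epsilon_\kappa$, and put
\[
\psi(p)=\bigotimes_{r=1}^{\kappa}\beta\Big(\tfrac4{\sqrt t}\langle\epsilon_r,V(p)\rangle\Big).
\]
It is a unit vector with at most $2^\kappa=M^{O(1)}$ nonzero entries.

We average over only $M^{O(1)}$ shifts, so that the result can be evaluated quickly at any
position. Let $J=\min(M^4,\lceil t/4\rceil)$, $g=\lceil t/4\rceil/J$, and
$S=\{0,g,\dots,(J-1)g\}\subseteq[0,t/4]$. With one more sign vector $\epsilon_0$, define
\[
z(p)=\Big(\frac1J\sum_{\sigma\in S}\psi(p+\sigma)^2\Big)^{1/2},\qquad
\zeta(p)=\langle\epsilon_0,z(p)\rangle,
\]
where the square and the square root are taken entrywise. Again $z(p)$ is a unit vector
with $M^{O(1)}$ nonzero entries.

\begin{lemma}\label{lem:average}\leavevmode
\begin{enumerate}
\item $\E\,\zeta(p)^2=1$, and
$\E\,|\zeta^X(p)-\zeta^Y(q)|^2\lesssim\frac1{tJ}\sum_{\sigma\in S}\|V^X(p+\sigma)-V^Y(q+\sigma)\|^2$.
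\item If the outcome is good and $\ed_{[0,L)}(X,Y)\ge t$, then
$\Pr[\,|\zeta^X(p)-\zeta^Y(p)|\ge1\,]\ge1/24$ for each $|p|\le L$.
\item If the outcome is good, then $\E\,|\zeta(p)-\zeta(p+s)|^2\lesssim1/M$ for $|p|\le mL$ and
$0\le s\le t/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $1-\prod_r\lambda_r\le\sum_r(1-\lambda_r)$ for $\lambda_r\in[0,1]$. Applied to inner
products, this shows that the squared distance between two tensor products of nonnegative
unit vectors is at most the sum of the squared distances between their factors. Hence,
by~\eqref{eqn:signs},
$\E\|\psi^X(p)-\psi^Y(q)\|^2\le4\pi^2\kappa\|V^X(p)-V^Y(q)\|^2/t$. The triangle inequality in
$\R^S$, applied to each entry, gives
\[
\|z^X(p)-z^Y(q)\|^2\le\frac1J\sum_{\sigma\in S}\|\psi^X(p+\sigma)-\psi^Y(q+\sigma)\|^2 .
\]
Now apply~\eqref{eqn:signs} to $\epsilon_0$.

(ii) Fix $\sigma,\sigma'\in S$. By Lemma~\ref{lem:concat}(ii) and~\eqref{eqn:signs}, the arguments
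of the $r$-th factors of $\psi^X(p+\sigma)$ and $\psi^Y(p+\sigma')$ differ by at least $2$ with
probability at least $1/12$. If this happens for some $r$, the two vectors have disjoint
supports. It happens for all pairs $\sigma,\sigma'$ with probability at least
$1-M^8(11/12)^\kappa\ge1/2$. In that case $\|z^X(p)-z^Y(p)\|^2=2$, and we
apply~\eqref{eqn:signs} to $\epsilon_0$.

(iii) Write $s=ig+s'$ with $0\le s'<g$. The averages defining $z(p)$ and $z(p+ig)$ differ in at
most $i$ terms each. Since $(\sqrt A-\sqrt{A'})^2\le|A-A'|$ and $Jg\ge t/4$, we get
$\|z(p)-z(p+ig)\|^2\le2i/J\le8/M$. If $s'>0$, then $g>1$, and so $s'<g=t/(4M^4)$. The remaining
shift by $s'$ is then bounded by part (i) and Lemma~\ref{lem:concat}(iii).
\end{proof}

\subsubsection{Keeping the large Fourier coefficients}

Let $H=mL$, and let $Q$ be the least prime that is at least $4H$; thus $Q\le8H$. Our window is
\[
W(q)=(1-q^2/H^2)^m\ \text{ for }|q|\le H,\qquad W(q)=0\ \text{ otherwise}.
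\]
It satisfies $W(q)\ge1/2$ for $|q|\le L$, and $|W(q+s)-W(q)|\le2|s|/L$. Choose
$a\in\Z_Q\setminus\{0\}$ and $b\in\Z_Q$ uniformly and independently. For $\omega\in\Z_Q$ and each
power of two $N\le Q$, define
\[
\mu_N(\omega)=\frac1{\sqrt N}\sum_{k=0}^{N-1}\ee\Big(\frac{k(a\omega+b)}Q\Big),\qquad
y_{N,\omega}(p)=\frac{\mu_N(\omega)}Q\sum_qW(q)\,\zeta(p+q)\,\ee\Big(-\frac{\omega q}Q\Big).
\]
Since $a\omega+b$ is uniform, $\E|\mu_N(\omega)|^2=1$. So for every $f$ on $\Z_Q$,
\begin{equation}\label{eqn:energy}
\E_{a,b}\sum_{N,\omega}|\mu_N(\omega)\hat f(\omega)|^2\lesssim\frac1Q\sum_q|f(q)|^2 .
\end{equation}
In particular, $\E\|y(p)\|^2\lesssim1$.

Let $\mathrm{soft}(y)$ decrease the modulus of every coordinate of $y$ by $1/M$, stopping at zero
and keeping the argument. This map is $1$-Lipschitz. Let $\gamma$ equal $1$ on $[0,M]$, equal $0$
on $[2M,\infty)$, and be linear in between. Put
\[
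G(y)=\gamma(\|y\|)\,\mathrm{soft}(y).
\]
Then $\|G(y)\|\le\min(\|y\|,2M)$, and $G$ commutes with multiplying coordinates by numbers of
modulus one. Moreover, $G$ is $3$-Lipschitz. Indeed, unless $G(y)=G(y')=0$, we may assume that
$\|y\|\le2M$, and then
\[
\|G(y)-G(y')\|\le|\gamma(\|y\|)-\gamma(\|y'\|)|\cdot2M+\|y-y'\|\le3\|y-y'\|.
\]
Call $\omega$ \emph{low} if $\tn{\omega/Q}\le M/t$, and let $\Pi$ keep only the coordinates with
low $\omega$. Define
\[
w(p)=\Pi\,G(y(p)).
\]
This vector uses the previous field only within $(m+4)L\le R-R_{j-1}$ of $p$. We write $U_s$ for
the map that multiplies coordinate $(N,\omega)$ by $\ee(\omega s/Q)$.

\begin{lemma}\label{lem:sparse}\leavevmode
\begin{enumerate}
\item $\E\|w^X(0)-w^Y(0)\|^2\lesssim\frac1Q\sum_{|q|\le H}\E\,|\zeta^X(q)-\zeta^Y(q)|^2$.
\item If the outcome is good and $\ed_{[0,L)}(X,Y)\ge t$, then $\|w^X(0)-w^Y(0)\|\gtrsim1$ with
probability at least $1/200$.
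\item $\E\|w(0)-w(s)\|^2\lesssim M|s|/t$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\zeta^X-\zeta^Y$ and $f=W\Delta$. The coordinates of $y^X(0)-y^Y(0)$ are
$\mu_N(\omega)\hat f(\omega)$. So (i) follows from~\eqref{eqn:energy} and the Lipschitz bound
for $G$.

(ii) By Lemma~\ref{lem:average}(ii), the fraction of $q\in[-L,L]$ with $|\Delta(q)|\ge1$ has
expectation at least $1/24$. It is therefore at least $1/48$ with probability at least $1/48$.
In that case
\[
\sum_\omega|\hat f(\omega)|^2\ge\frac1Q\cdot\frac{2L}{48}\cdot\frac14\ge\frac1{768m}.
\]

We claim that little of this sum comes from frequencies that are not low. If $t\le2M$, there are
none. Otherwise let $s_0=t/M$. For $\omega$ not low, \eqref{eqn:dirichlet} shows that the average
of $|\ee(\omega s/Q)-1|^2$ over $0\le s<s_0$ is at least $1$. Hence
\[
\sum_{\omega\text{ not low}}|\hat f(\omega)|^2\le
\frac1{s_0}\sum_{s=0}^{s_0-1}\frac1Q\sum_q|f(q+s)-f(q)|^2 .
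\]
Now $f(q+s)-f(q)=(W(q+s)-W(q))\Delta(q+s)+W(q)(\Delta(q+s)-\Delta(q))$. The first term has second
moment $O(M^{-2})$, and the second has second moment $\lesssim1/M$ by
Lemma~\ref{lem:average}(iii). By Markov's inequality, the left side is at most $M^{-1/2}$ with
probability $1-o(1)$. So with probability at least $1/50$, the low frequencies contribute at least
$1/(1000m)$. This event does not involve $a$ and $b$. Fix signs for which it holds.

Sort the values $|\hat f(\omega)|^2$ of the low frequencies as $\lambda_1\ge\lambda_2\ge\cdots$. Since
$\sum_k\lambda_k\le\sum_NN\lambda_N$, where $N$ ranges over powers of two, some $N$ has
$N\lambda_N\gtrsim1$. Let $Z$ count those of the first $N$ frequencies for which
$\tn{(a\omega+b)/Q}\le1/(2N)$. Each is counted with probability at least $1/(2N)$, so $\E Z\ge1/2$.
Two distinct frequencies are mapped to a uniform pair of distinct residues, so
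$\E Z^2\le\E Z+(\E Z)^2$. Therefore $\Pr[Z>0]\ge1/3$. By~\eqref{eqn:dirichlet}, a counted frequency
has
\[
|y^X_{N,\omega}(0)-y^Y_{N,\omega}(0)|^2\ge\frac4{\pi^2}N\lambda_N\gtrsim1 .
\]
Overall, such a low coordinate exists with probability at least $1/150$. With probability $1-o(1)$,
both $y^X(0)$ and $y^Y(0)$ have norm at most $M$. Then $G$ moves each of their coordinates by at most
$1/M$, which proves (ii).

(iii) For $|s|>t/M$, use $\E\|w(p)\|^2\lesssim1$. Otherwise, write $y(s)=U_sy'$, where $y'$ is defined
like $y(0)$ with $W(q-s)$ in place of $W(q)$. By~\eqref{eqn:energy},
$\E\|y'-y(0)\|^2\lesssim(s/L)^2\le(s/t)^2$. We have
\[
w(s)-w(0)=\Pi U_s\big(G(y')-G(y(0))\big)+\Pi(U_s-U_0)\,G(y(0)),
\]
and $\Pi(U_s-U_0)$ has operator norm at most $2\pi M|s|/t$. So the expectation is
$\lesssim(Ms/t)^2\le M|s|/t$.
\end{proof}

\subsubsection{Finalization of the proof of Theorem~\ref{thm:field}}\label{sec:final}

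Take $M^{10}$ copies of $w$. They share the lower levels and have independent choices of
$\epsilon_0,\dots,\epsilon_\kappa,a,b$. Define
\[
v_{j,t}(p)=\Lambda M^{-5}\big(w^{(1)}(p),\dots,w^{(M^{10})}(p)\big),
\]
where $\Lambda$ is a sufficiently large fixed power of $\log n$. A squared distance between two such
vectors is $\Lambda^2$ times an average over the copies.

Part (i) of the three lemmas gives property (i) with $D_j\lesssim D_{j-1}+M^3$. Hence
$D_j\le M^3(\log n)^{O(h)}=M^{O(1)}$.

For property (ii), condition on a good outcome. By Lemma~\ref{lem:sparse}(ii) and the Chernoff bound,
except with probability $e^{-M}$, at least a $1/400$ fraction of the copies differ by $\gtrsim1$. The
choice of $\Lambda$ makes the squared distance at least $1$.

For property (iii), condition on any outcome of the lower levels. By Lemma~\ref{lem:sparse}(iii), the
expectation is $\lesssim M|s|/t$, and so at most $M^2|s|/t$. We are averaging $M^{10}$ independent
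variables in $[0,16\Lambda^2M^2]$. By Hoeffding's inequality, the average exceeds its expectation by
$M^{-2}$ with probability at most $\exp(-M^2/(128\Lambda^4))\le e^{-M}$.

Thus $\eta_j\le n^{O(1)}\eta_{j-1}+e^{-M}$, as required. Finally, at every level the vectors have
dimension $n^{O(1)}$ and norm at most $2\Lambda M$. So $\psi$ is supported in a fixed box of side
$n^{O(1)}$ in $\Z^\kappa$, and each copy needs $\log^{O(1)}n$ random bits. The whole seed has $M^{O(1)}$
bits. \qed

\subsection{Proof of Theorem~\ref{thm:chart}}

Translate so that $B=[0,L)$. It suffices to describe one copy of $w$ for one threshold. We present the
algorithm in exact arithmetic and discuss precision at the end.

\subsubsection{Replacing the coefficients by polynomials}

For each position, use the first of the given charts that covers it. Let $\tilde\zeta$ be the signal
obtained from these approximate vectors in place of the true ones. Any single value $\tilde\zeta(q)$
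with $|q|\le H$ can be computed in time $M^{O(1)}$. We recompute it whenever it is needed. Each step from
the previous field to $\zeta$ is $n^{O(1)}$-Lipschitz. For the last inner product this holds because $z$
has $M^{O(1)}$ nonzero entries, which also gives $|\zeta|\le M^{O(1)}$. Thus
$|\tilde\zeta(q)-\zeta(q)|\le n^{O(1)}\varepsilon$. Define
\[
\tilde y_{N,\omega}(p)=\frac{\mu_N(\omega)}Q\sum_{q=L-H}^{H}
\Big(1-\frac{(q-p)^2}{H^2}\Big)^m\tilde\zeta(q)\,\ee\Big(-\frac{\omega q}Q\Big).
\]
The range of the sum does not depend on $p$, so this is a polynomial in $p$ of degree at most $2m$. For
$p\in B$, the weight of each term is $W(q-p)$. Every $q$ outside the range has $|q-p|\ge H-L$, and hence
$W(q-p)\le(2/m)^m\le2^{-m}$. It follows that $y(p)$ is within $n^{O(1)}(\varepsilon+2^{-m})$ of
$U_p\tilde y(p)$, and so
\begin{equation}\label{eqn:approx}
\|w(p)-\Pi U_pG(\tilde y(p))\|\le n^{O(1)}(\varepsilon+2^{-m})\qquad\text{for }p\in B.
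\end{equation}

\subsubsection{Finding the large coefficients in small space}

\begin{lemma}\label{lem:heavy}
Given $p\in B$, in time $L\cdot M^{O(1)}$ and space $M^{O(1)}$ we can compute $\|\tilde y(p)\|^2$, or any one
coordinate of $\tilde y(p)$. If $\|\tilde y(p)\|\le3M$, then within the same bounds we can list $M^{O(1)}$
coordinates that include all those of modulus at least $M^{-2}$.
\end{lemma}

\begin{proof}
One coordinate is computed from its definition. For the rest, treat each $N$ separately. Let $f(q)$ be the
weighted value of $\tilde\zeta(q)$ in the sum above, and zero outside its range, so that
$\tilde y_{N,\omega}(p)=\mu_N(\omega)\hat f(\omega)$. On $\Z_Q$ define
\[
f'(q)=f(aq)\,\ee(bq/Q),\qquad F(q)=\frac1{\sqrt N}\sum_{k=0}^{N-1}f'(q+k).
\]
Then $\widehat{f'}(a\omega+b)=\hat f(\omega)$, and so $\hat F(a\omega+b)=\tilde y_{N,\omega}(p)$. Since $F$ is a
moving sum, we can enumerate its values in order, from any starting point, with $O(Q)$ evaluations of $f$ in
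total and $O(1)$ stored numbers. Parseval's identity then gives $\|\hat F\|^2$.

For a power of two $K<2Q$ and $i\in\Z_K$, let
\[
E_{K,i}=\frac1Q\sum_q\Big|\frac1K\sum_{k=0}^{K-1}F(q+k)\,\ee\Big(-\frac{ki}K\Big)\Big|^2
=\sum_\xi|\hat F(\xi)|^2\,\Big|\frac1K\sum_{k=0}^{K-1}\ee\Big(k\Big(\frac\xi Q-\frac iK\Big)\Big)\Big|^2 .
\]
In the first expression, the inner sum for $q+1$ is obtained from that for $q$ by adding $F(q+K)-F(q)$ and
multiplying by $\ee(i/K)$. So two simultaneous enumerations of $F$ compute $E_{K,i}$. The second expression
shows two things. By Parseval's identity on $\Z_K$, we have $\sum_iE_{K,i}=\|\hat F\|^2\le9M^2$.
By~\eqref{eqn:dirichlet}, if $|\hat F(\xi)|\ge M^{-2}$ and $\tn{\xi/Q-i/K}\le1/(2K)$, then $E_{K,i}\ge M^{-4}/3$.

Start with $K=1$ and the single candidate $i=0$. At each stage, keep the candidates with
$E_{K,i}\ge M^{-4}/4$; there are $O(M^6)$ of them. Then double $K$ and replace each kept $i$ by $2i-1$, $2i$,
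and $2i+1$. By induction, for every $\xi$ with $|\hat F(\xi)|\ge M^{-2}$, some kept $i$ has
$\tn{\xi/Q-i/K}\le1/(2K)$. Once $K\ge Q$, each kept $i$ leaves at most two possibilities for $\xi$. We list
the corresponding $\omega=a^{-1}(\xi-b)$.
\end{proof}

\subsubsection{Finalization of the proof of Theorem~\ref{thm:chart}}

The function $\|\tilde y(p)\|^2$ is a polynomial in $p$ of degree at most $4m$. We compute it by
Lemma~\ref{lem:heavy} and interpolation. Let $A=\{p\in B:\|\tilde y(p)\|^2\le5M^2\}$. On $B\setminus A$ we have
$G(\tilde y(p))=0$. We need all coordinates that exceed $1/M$ somewhere on $A$, and we cannot afford to search
at every point of $A$. A few well-chosen points suffice, as in the construction of barycentric
spanners~\cite{AK}.

If $|A|\le2m+1$, take all points of $A$ as \emph{nodes}. Otherwise start with any $2m+1$ nodes in $A$. While the
Lagrange basis polynomial of some node has absolute value greater than $2$ at some $p\in A$, replace that node
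by $p$. This multiplies the absolute value of the Vandermonde determinant of the nodes by more than $2$. That
value is a positive integer bounded by $L^{O(m^2)}$, so there are $\log^{O(1)}n$ replacements. Each is found by
one scan of $B$.

At the end, every polynomial of degree at most $2m$ is bounded on $A$ by $2(2m+1)\le M$ times its largest modulus
at a node. So a coordinate of modulus greater than $1/M$ somewhere on $A$ has modulus at least $M^{-2}$ at a node.
Applying Lemma~\ref{lem:heavy} at each node gives a set $\Omega$ of $M^{O(1)}$ coordinates that contains the
support of $G(\tilde y(p))$ for every $p\in B$. We interpolate the polynomials of these coordinates.

The chart stores $\Omega$, these polynomials, and the polynomial $\|\tilde y(p)\|^2$. They determine
$G(\tilde y(p))$ for every $p\in B$, and~\eqref{eqn:approx} bounds the error. The bounds on the size of the chart
and on its evaluation time do not depend on the charts it was built from. Hence the exponents do not grow
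with $j$.

Finally, $\log^{O(1)}n$ bits per number suffice. The moving sums take $n^{O(1)}$ steps with multipliers of modulus
one. Interpolation and evaluation amplify errors by at most $L^{O(m^2)}$. The Lagrange tests are exact
computations on integers, and the tests against $5M^2$ and $M^{-4}/4$ have constant-factor slack. So rounding
adds less than $2^{-m}$ to the error. \qed

\section{Applications}

\subsection{Strings stored in pieces}

Suppose that $x$ and $y$ are cut into contiguous pieces, at unrelated places, and that the pieces are held by
different machines sharing a seed. By Theorem~\ref{thm:sketch}, each machine can read its piece once and send one
message of $M^{O(1)}$ bits. A referee who knows the order of the pieces concatenates the sketches and obtains an
$M^{O(1)}$ approximation of $\ed(x,y)$. A machine need not know where its piece occurs. The same messages
therefore serve for any two strings of length at most $n$ assembled from the pieces, provided these strings are
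chosen independently of the seed.

\subsection{Pattern matching}

\begin{theorem}\label{thm:pm}
There is an algorithm that reads a pattern $P$ of length $n$ and then a text $T$, each once, using $M^{O(1)}$ bits
of memory and $M^{O(1)}$ amortized time per symbol. After reading $T[s+n-1]$, it outputs an $M^{O(1)}$
approximation of $d(s)=\ed(P,T[s,s+n))$. Each output is correct with high probability.
\end{theorem}

The difficulty is the beginning of the pattern. Comparing it to the text requires low-level charts, which are
discarded long before the answer is due. As in the exact algorithm of Porat and Porat~\cite{PP}, we test longer
and longer prefixes, and use the periodicity forced by overlapping occurrences.

\begin{proof}
For an interval $K\subseteq[0,n)$, let $d_K(s)=\ed(P[K],T[s+K])$. Let $r$ be the largest level with $R_r\le n/4$.
Partition $[0,n)$ into
\[
K_j=[R_j,R_{j+1})\ \text{ and }\ K'_j=[n-R_{j+1},n-R_j)\quad(j<r),\qquad K_r=[R_r,n-R_r).
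\]
Each interval $K$ with index $j$ is a union of $M^{O(1)}$ intervals $[p,p+L_j)$ such that
$[p-R_j,p+R_j]\subseteq[0,n)$. Let $e_K(s)$ be the sum of the estimates $\est_j$ that compare these positions $p$ of
$P$ with the positions $s+p$ of $T$. By~\eqref{eqn:est} and Fact~\ref{fct:ed}(i), there is $\Gamma=M^{O(1)}$ such
that, with high probability,
\[
d_K(s)\le e_K(s)\le\Gamma\,d(s).
\]
Each output will depend on $n^{O(1)}$ of these inequalities, so we assume that they hold.

A sketch of $P$ contains all the pattern charts needed. For the text, we build the level-$j$ chart of each interval
$[iL_j,(i+1)L_j)\subseteq[R_j,\infty)$ as soon as $T[(i+1)L_j-1+R_j]$ arrives, for $j=0,\dots,r$ in this order. We
keep it for $10R_{j+1}$ steps. The charts required by Theorem~\ref{thm:chart} are present, because $L_j$, $R_j$, and
$R_{j-1}$ are multiples of $L_{j-1}$. The values $e_{K_r}(s)$ and $e_{K'_j}(s)$ can then be computed at time $s+n-1$.
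For $j<r$, the value $e_{K_j}(s)$ can be computed from time $s+R_{j+1}+R_j$ until time $s+10R_{j+1}$.

It remains to handle the prefix $[0,R_r)$. For each $k\in\{0,1,2,4,\dots\}$ up to $2n$, we maintain sets
$A_0,\dots,A_r$ of starting positions such that
\begin{equation}\label{eqn:sets}
d(s)\le k\ \Longrightarrow\ s\in A_j\ \Longrightarrow\ d_{[0,R_j)}(s)\le c_j\Gamma k,
\end{equation}
where $c_0=0$ and $c_{j+1}=4c_j+5$. The set $A_0$ contains all positions. For $j\ge1$, we describe $A_j$ separately
on each \emph{zone} $[iR_j/2,(i+1)R_j/2)$.

Fix a zone of level $j+1$, and let $A'$ be the set of its positions $s\in A_j$ with $e_{K_j}(s)\le\Gamma k$. The set
$A'$ contains every $s$ in the zone with $d(s)\le k$, and its members satisfy
$d_{[0,R_{j+1})}(s)\le(c_j+1)\Gamma k$. If $A'$ is empty, let $A_{j+1}$ be empty on the zone. Otherwise let
$s_0=\min A'$, $s_1=\max A'$, and $\delta=s_1-s_0$.

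If $\delta<R_j$, let $A_{j+1}$ equal $A'$ on the zone. To describe it, we save $s_0$, $s_1$, the text charts that
determine $e_{K_j}$ on the zone, and the descriptions of $A_j$ on the at most three level-$j$ zones that meet
$[s_0,s_1]$.

If $\delta\ge R_j$, let $A_{j+1}$ consist of all $s\ge s_0$ in the zone with $e_{K_j}(s)\le\Gamma k$. We save only $s_0$
and the charts. To check~\eqref{eqn:sets} for such an $s$, let $I=[0,R_j)$ and consider the strings
\[
T[s+I],\quad P[s-s_0+I],\quad T[s+\delta+I],\quad P[\delta+I],\quad T[s_1+I],\quad P[I].
\]
The five consecutive pairs are aligned by the starting positions $s_0,s_1,s,s_0,s_1$, respectively. All three pattern
intervals lie in $[0,R_{j+1})$, and $\delta+I\subseteq K_j$. By Fact~\ref{fct:ed}(i), the third pair is at distance at
most $\Gamma k$, and each of the others is at distance at most $(c_j+1)\Gamma k$. In fact the third pair and $K_j$ itself
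are both bounded through $e_{K_j}(s)$, so
\[
d_{[0,R_{j+1})}(s)\le d_I(s)+d_{K_j}(s)\le\big(3(c_j+1)+c_j+2\big)\Gamma k=c_{j+1}\Gamma k,
\]
where for the last pair we used the sharper bound $d_I(s_1)\le c_j\Gamma k$, valid since $s_1\in A_j$.

A level-$j$ description thus has $3^jM^{O(1)}=M^{O(1)}$ bits and answers membership queries in time $M^{O(1)}$. We compute
the description for a level-$j$ zone by scanning the zone $2R_j$ steps after its start, when everything it needs is
available. We keep it for $10R_{j+1}$ steps. So $O(M)$ descriptions are stored for each $j$ and $k$. Since
$4R_r\le n<4R_{r+1}$, we can test whether $s\in A_r$ at time $s+n-1$.

At that time we find the least $k$ with $s\in A_r$, and output
\[
c_r\Gamma k+e_{K_r}(s)+\sum_{j<r}e_{K'_j}(s).
\]
By~\eqref{eqn:sets} and Fact~\ref{fct:ed}(i), this is at least $d(s)$. Since $k\le2d(s)$ and $c_r=2^{O(h)}$, it is at most
$M^{O(1)}d(s)$.
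\end{proof}

\end{document}
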